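\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage[small]{titlesec}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\FS}{\varphi_{FS}}
\newcommand{\Xr}{X_{reg}}
\newcommand{\cE}{\mathcal{E}(X,\xi)}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{center}
{\large \bf Expanding K\"ahler-Ricci solitons out of singular K\"ahler cones}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $Y$ be a normal affine cone with arbitrary singularities, and let $X\to Y$ be an equivariant projective fibration with $X$ log terminal and $K_X$ relatively ample. We classify the expanding K\"ahler-Ricci solitons on $X$ with proper potential. They correspond bijectively to the homogeneous plurisubharmonic functions on $Y$ whose logarithm has zero Lelong numbers away from the vertex. Thus every K\"ahler cone is the initial condition of a unique such soliton on its canonical modification. Every complete shrinking soliton whose Fano fibration is birational continues through its cone as an expanding soliton on the relative canonical model, which is the flip when the contraction is small. The construction rests on a partial $C^0$ estimate for a degenerating family of compact twisted solitons.
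\end{abstract}

\section{Introduction}

Let $Y$ be a normal affine variety of positive dimension, acted on by an algebraic torus $T$. Let $\xi$ be a real holomorphic vector field such that $J\xi$ lies in the Lie algebra of the compact torus. We call $(Y,\xi)$ a \emph{cone} if the flow $\sigma_s$ of $\xi$ satisfies
$$\sigma_s^*y_j=e^{\lambda_js/2}y_j,\qquad \lambda_j>0,$$
for some $T$-eigenfunctions $y_1,\dots,y_l$ generating the coordinate ring. The vertex is $o=\{y=0\}$. We set $r^2=\sum|y_j|^{2/\lambda_j}$ and $dd^c=\sqrt{-1}\partial\overline\partial$. ``Invariant'' will mean invariant under the flow of $J\xi$, and hence under the compact torus that it generates.

\begin{definition}
A cone potential is an invariant plurisubharmonic (psh) function $u:Y\to[0,\infty)$ with $\sigma_s^*u=e^su$. It is admissible if $u\not\equiv0$ and the pull-back of $\log u$ to a resolution of $Y$ has zero Lelong numbers outside the fiber over $o$.
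\end{definition}

The function $\log u=\inf_s(\sigma_s^*u-s)-1$ is psh by Kiselman's minimum principle \cite{Ki}. Any cone potential with $u\geq cr^2$, $c>0$, is admissible. This includes the potential of any K\"ahler cone metric with bounded transverse potentials.

Throughout, $\pi:X\to Y$ is a $T$-equivariant projective morphism with $\pi_*\mathcal O_X=\mathcal O_Y$, such that
\begin{equation}\label{setup}
X \text{ is normal with log terminal singularities},\quad \dim X=n,\quad K_X\text{ is $\pi$-ample}.
\end{equation}
We do not require $\pi$ to be birational, and we identify functions on $Y$ with their pull-backs. Hermitian metrics on $K_X$ are written additively as weights $\vp$. Thus $e^\vp$ is a volume form on $\Xr$, and $\xi\vp=e^{-\vp}L_\xi e^\vp$ is a function.

\begin{definition}\label{defE}
Let $\cE$ be the set of invariant, locally bounded psh weights $\vp$ on $K_X$ which are smooth on $\Xr$, and for which $\omega=dd^c\vp$ and $f=\xi\vp$ satisfy on $\Xr$
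\begin{equation}\label{soliton}
\omega^n=e^{\vp-f},\qquad |\partial f|^2_\omega\leq f,\qquad f\to\infty\ \text{ as }\ r\to\infty.
\end{equation}
\end{definition}

The first condition gives the expanding soliton equation $Ric(\omega)+\omega=dd^cf=L_\xi\omega$. When $X$ is smooth, $\cE$ is exactly the set of complete expanding gradient K\"ahler-Ricci solitons with vector field $\xi$ and proper potential (Lemma \ref{complete}). No curvature condition is imposed. Each $\vp\in\cE$ generates the K\"ahler-Ricci flow $\omega_t=t\sigma^*_{-\log t}\omega$, $t>0$. Our main result describes all of these flows.

\begin{theorem}\label{main}
For every $\vp\in\cE$, the limit
\begin{equation}\label{cone}
u=\lim_{s\to\infty}e^{-s}(\sigma_s^*\vp-\vp)
\end{equation}
exists in $L^1_{loc}$, so that $\omega_t\to dd^cu$ as currents when $t\to0$. Moreover:
\begin{enumerate}
\item The map $\vp\mapsto u$ is a bijection from $\cE$ onto the set of admissible cone potentials on $Y$.
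\item If $\vp,\vp'$ correspond to $u,u'$ and $u'\leq u$, then $\vp'\leq\vp$.
\item If $u$ is continuous and positive on $Y\setminus\{o\}$, the limit (\ref{cone}) is locally uniform on $X$.
\end{enumerate}
\end{theorem}

Every normal variety has a unique canonical modification, that is, a projective birational model with canonical singularities and relatively ample canonical class (\cite{BCHM}, \cite[Theorem 1.31]{Ko}). It is equivariant by uniqueness. On the other hand, an expanding soliton on a resolution makes the canonical bundle positive, so that resolution is the canonical modification. We obtain the following.

\begin{corollary}\label{cor}
Let $u$ be an admissible cone potential on any cone $(Y,\xi)$, and let $X$ be the canonical modification of $Y$. Then $dd^cu$ is the initial condition of a unique soliton in $\cE$. It is the initial condition of a smooth complete expanding soliton with vector field $\xi$ on an equivariant resolution of $Y$ if and only if $X$ is smooth.
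\end{corollary}

The problem of flowing out of a K\"ahler cone by a soliton goes back to the examples of Cao \cite{Ca} and Feldman-Ilmanen-Knopf \cite{FIK}. Siepmann \cite{Si} treated Ricci-flat cones. The closest earlier results are due to Conlon-Deruelle \cite{CD} and Conlon-Deruelle-Sun \cite{CDS}. They prove existence, and uniqueness among solitons with quadratic curvature decay with derivatives, when $Y\setminus\{o\}$, the cone metric and the canonical modification are all smooth. Corollary \ref{cor} removes the three smoothness assumptions and the curvature assumption. Further explicit examples are in \cite{L,Ci}. In complex dimension one, expanding solitons with rough initial data were classified by Peachey-Topping \cite{PT}.

Singular cones and singular models are needed for flowing through singularities. In \cite{FIK}, a shrinking soliton converges to a cone, and the flow continues as an expanding soliton on a different space. Song \cite{So} conjectured that such transitions model the birational surgeries in the analytic minimal model program of \cite{ST}; see \cite{CHL1,CHL2} for recent progress with asymptotically conical models. By Sun-Zhang \cite[Theorem 3.1]{SZ}, a complete noncompact shrinking gradient K\"ahler-Ricci soliton $(X^-,\omega^-,\xi)$ admits an equivariant projective fibration $X^-\to Y$ onto a cone $(Y,\xi)$, with $-K_{X^-}$ relatively ample. We show that the transition exists whenever this map is birational.

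\begin{theorem}\label{flip}
Suppose that $X^-\to Y$ is birational, and let $X^+=\operatorname{Proj}_Y\bigoplus_{m\geq0} H^0(X^-,mK_{X^-})$. As $t\to0^-$, the flow $|t|\sigma^*_{-\log|t|}\omega^-$ converges as currents to $dd^cu$, where $u$ is a cone potential with $C^{-1}r^2\leq u\leq Cr^2$. There is a unique soliton in $\mathcal E(X^+,\xi)$ whose cone potential is $u$.
\end{theorem}

When $X^-\to Y$ is small, $X^+$ is its flip. The solitons of Theorem \ref{main} also govern flows which have no symmetry and are only asymptotic to a cone at its vertex. For cones with smooth link, results of this kind are in \cite{CHL1}. Below, $\FS$ is the Fubini-Study weight defined in (\ref{FS}).

\begin{theorem}\label{tangent}
Let $u$ be a continuous cone potential, positive on $Y\setminus\{o\}$, and let $\vp$ be its soliton. Let $\Psi_t$, $0<t\leq t_0$, be a smooth family of strictly psh weights on $tK_X$ over $\Xr\cap\{r\leq r_0\}$, solving $\partial_t\Psi_t=\log(dd^c\Psi_t)^n$. Suppose that $\Psi_t-t\FS$ is bounded and converges uniformly, as $t\to0$, to a function $v$ with $v=u+o(r^2)$ at the vertex. Then, uniformly on bounded subsets of $\Xr$,
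$$t^{-1}\sigma_{\log t}^*\Psi_t-n\log t+n\longrightarrow\vp\qquad (t\to0).$$
\end{theorem}

The existence proof has some resemblance to the approach of Phong-Song-Sturm \cite{PSS} to degenerating solitons on Fano manifolds. There, the weighted volume form is viewed as a Hermitian metric, the weight cancels the uncontrolled Hessian of the Ricci potential in the Bochner formula, and the limit is controlled by comparing this metric with a Fubini-Study metric of fixed degree. That comparison is the partial $C^0$ estimate. Since compact expanding solitons are Einstein, we work with compact \emph{twisted} solitons. The twisting form $N\,dd^c\log_+(u/N)$ is nonnegative and moves off to infinity as $N\to\infty$, but it forces the limit to have cone potential $u$. As the variety is fixed, we use barriers rather than the Cheeger-Colding theory and the peak sections used in \cite{PSS}.

Compact singular solitons have been used in a different way by Wang-Zhu \cite{WZ} to construct shrinking solitons with large symmetry. The role of Lelong numbers, and the shift in time in our uniqueness proof, are modeled on the work of Guedj-Zeriahi \cite{GZ} and Di Nezza-Lu \cite{DL} on compact manifolds.

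All convergence to the cone in this paper is at the level of potentials and currents. We end with two questions that this leaves open.

\medskip
\noindent $\bullet$ For continuous $u\geq cr^2$, is the metric completion of $(\Xr,\omega_t)$ homeomorphic to $X$, and does it converge in the pointed Gromov-Hausdorff sense to a metric on $Y$ as $t\to 0$?

\medskip
\noindent $\bullet$ Do cone potentials with positive Lelong numbers correspond to complete solitons whose potential is not proper?

\section{Compactification and reference metrics}

Choose $m$ and $T$-eigensections $\Omega_0,\dots,\Omega_p$ generating $mK_X$, such that $(y,[\Omega])$ is a closed embedding of $X$ in $\mathbb C^l\times\mathbb P^p$. Set
\begin{equation}\label{FS}
\FS=\frac1m\log\sum|\Omega_i|^2,\qquad \ell=\log(1+|y|^2).
\end{equation}
For large $r$, the function $\ell$ is comparable to $\log r^2$.

Let $Z$ be an equivariant projective resolution of the closure of $X$ in $\mathbb P^l\times\mathbb P^p$, obtained by blow-ups outside $\Xr$, such that $E=Z\setminus\Xr=\bigcup E_i$ is a simple normal crossing divisor. Let $X'\subset Z$ be the preimage of $X$. The forms $\alpha=dd^c\ell$ and $\beta=dd^c\FS$ extend to smooth semipositive forms on $Z$.

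Let $z_i$ be a defining section of $E_i$. By Kodaira's lemma, there are $\delta_i>0$ and invariant Hermitian metrics with $|z_i|\leq1$ such that, with
$$b=\sum\delta_i\log|z_i|^2,\qquad \vp_*=\FS+\ell+b,$$
the form $\theta=dd^c\vp_*$ on $\Xr$ extends to a K\"ahler form on $Z$. We have $b\leq0$, $b\to-\infty$ along $E$, and $\ell\leq C(1-b)$. The functions $\xi\FS$, $\xi\ell$ and $\xi b$ are smooth on $Z$. Hence $\sigma_s^*$ changes each of $\FS,\ell,b$ by at most $C|s|$.

The function $e^{-\ell}$ vanishes along $Z\setminus X'$, and $X$ is log terminal. We can therefore fix $k>0$ such that
\begin{equation}\label{mu}
\mu:=e^{\FS-k\ell}=\prod|z_i|^{2a_i}\,dV,\qquad a_i>-1,
\end{equation}
where $dV$ is a smooth invariant volume form on $Z$.

Under a holomorphic map between manifolds which is generically a submersion, a psh function has zero Lelong number at the image of a point if and only if its pull-back has zero Lelong number at that point \cite{F}. So admissibility can be tested on $X'\cap\{r>0\}$.

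We will use the following known facts.
\begin{enumerate}
\item[(A)] \cite{EGZ1} Let $\eta$ be a smooth closed semipositive form on $Z$ with $\int\eta^n>0$, and let $0\leq F\in L^q$, $q>1$, $F\not\equiv 0$. There is a unique bounded $\eta$-psh function $\rho$ with $\sup\rho=0$ and $(\eta+dd^c\rho)^n=cF\,dV$ for some $c>0$.
\item[(B)] \cite{EGZ2} Let $v$ be a bounded psh function with $(dd^cv)^n\geq F\,dV$, where $F\geq0$ is continuous. If a $C^2$ function $h$ touches $v$ from above at $x$, then $dd^ch\geq0$ and $(dd^ch)^n\geq F\,dV$ at $x$.
\item[(C)] \cite{W} A psh function with bounded Laplacian, whose Monge-Amp\`ere density is positive and H\"older continuous, is locally $C^{2,a}$ for some $a>0$, with estimates.
\item[(D)] (Hartogs' lemma) If $C\theta$-psh functions $v_j$ converge in $L^1_{loc}$ to a $C\theta$-psh function $v$, then $\limsup_j\max_K(v_j-h)\leq\max_K(v-h)$ for $K$ compact and $h$ continuous.
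\end{enumerate}

Finally, let $\rho$ be a bounded invariant $C\theta$-psh function on $Z$. Restricting it to the complex orbits of $\xi$ shows that $s\mapsto\rho(\sigma_sx)$ has second derivative at least $-C'$. Since this function is bounded on $\mathbb R$,
\begin{equation}\label{lip}
|\rho(\sigma_sx)-\rho(x)|\leq C''|s|,
\end{equation}
where $C''$ depends only on $C$ and $\sup|\rho|$.

\section{Geometric estimates}

We write $\Delta=\tr_\omega dd^c$, $\Delta_\xi=\Delta+\xi$ and $R=\tr_\omega Ric(\omega)$. Let $\vp$ be a smooth invariant strictly psh solution of $\omega^n=e^{\vp-f}$, where $f=\xi\vp$. Then $f$ is a Hamiltonian for $J\xi$. Together with the derivative of the equation along $\xi$, this gives
\begin{equation}\label{ident}
\xi f=|\partial f|^2,\qquad \Delta_\xi f=f,\qquad R+n=\Delta f=f-|\partial f|^2.
\end{equation}
In particular $s\mapsto\sigma_s^*\vp$ is convex. The weights
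\begin{equation}\label{Phi}
\Phi_t=t\sigma_{-\log t}^*\vp+n(t\log t-t)
\end{equation}
on $tK_X$ satisfy $dd^c\Phi_t=\omega_t$ and $\partial_t\Phi_t=\log\omega_t^n$.

\begin{lemma}\label{complete}
If $X$ is smooth, $\vp\mapsto dd^c\vp$ identifies $\cE$ with the set of complete gradient solitons $Ric(\omega)+\omega=L_\xi\omega$ with proper potential.
\end{lemma}

\begin{proof}
If $\vp\in\cE$, then $\sqrt{f+1}$ is proper and Lipschitz, so $\omega$ is complete. Conversely, given a soliton with potential $f$, set $e^\vp=e^f\omega^n$. Then $dd^c\vp=\omega$. Both $\xi\vp$ and $f$ are Hamiltonians for $J\xi$, so they agree for a unique choice of the additive constant in $f$. A complete expanding soliton has $R\geq-n$ \cite{PRS}. By (\ref{ident}), this means $|\partial f|^2\leq f$.
\end{proof}

\begin{lemma}\label{limit}
Let $\vp\in\cE$. The functions $\Phi_t-t\FS$, $0<t\leq1$, are locally uniformly bounded on $X$. As $t\to0$, they converge in $L^1_{loc}(X')$ to a cone potential $u$, which is also the limit (\ref{cone}). For all $D>0$ and $0<\delta\leq1$, there is $C$ such that
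\begin{equation}\label{growth}
\vp\geq\FS+D\ell+(1-\delta)u-C.
\end{equation}
\end{lemma}

\begin{proof}
By convexity $0\leq f\leq\sigma_1^*\vp-\vp$, so $f$ is locally bounded on $X$. Since $\xi f\leq f$, the functions $e^{-s}\sigma_s^*f$ decrease in $s$. Therefore
$$e^{-s}(\sigma_s^*\vp-\vp)=\int_0^se^{a-s}\,(e^{-a}\sigma_a^*f)\,da$$
lies between $0$ and $f$ for $s\geq 0$, and converges pointwise on $\Xr$. The limit agrees almost everywhere with a psh function $u$, which is invariant and homogeneous. It is constant on the compact connected fibers of $\pi$, so it descends to the normal variety $Y$. As $f$ is continuous, $u\leq f$ on all of $\Xr$.

The derivative of $\vp-\FS-D\ell-(1-\delta)u$ along $\xi$ is at least $\delta f-C_D$, which is positive for large $r$. The function itself is locally bounded, and (\ref{growth}) follows.
\end{proof}

\begin{proposition}\label{adm}
The cone potential of any $\vp\in\cE$ is admissible.
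\end{proposition}

\begin{proof}
Otherwise there are $\nu>0$ and a coordinate ball $\{|x|<1\}\Subset X'\cap\{r>0\}$ on which $u\leq C|x|^{2\nu}$. We may assume that $E$ meets the ball within the coordinate hyperplanes. For $\delta<1/2$, define on $B_\delta\setminus E$
$$G=-2n\log(\delta^2-|x|^2)-Bb+B'.$$
Choose $B>0$ so that $\theta^n\leq Ce^{\FS-Bb}$ on the ball. We have $dd^c(\FS+G)\leq C(\delta^2-|x|^2)^{-2}\theta$. So we can choose $B'>0$, independent of $\delta$, such that for $t\leq 1$,
$$\omega_t\leq t\,dd^c(\FS+G)\quad\Longrightarrow\quad\log\omega_t^n<\FS+G.$$
The function $G$ is positive and tends to $+\infty$ at the boundary of $B_\delta\setminus E$. Hence the maximum of $\Phi_t-t(\FS+G)$ on $(B_\delta\setminus E)\times[t_1,1]$ is attained at $t=t_1$. Letting $t_1\to0$ and using (D), we get
$$\Phi_t-t\FS\leq C\delta^{2\nu}+tG.$$
Take $\delta^{2\nu}=t$ and evaluate at $x=\frac{\delta}{2n}(1,\dots,1)$. The right side is at most $Ct\log(1/t)$ for small $t$. However, (\ref{growth}) gives on the whole ball
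$$\Phi_t-t\FS\geq(cD-C)\,t\log(1/t)-C_Dt,$$
with $c,C>0$ independent of $D$. For large $D$ this is a contradiction.
\end{proof}

\begin{proposition}\label{comparison}
If $\vp,\vp'\in\cE$ have cone potentials $u,u'$ with $u'\leq u$, then $\vp'\leq\vp$.
\end{proposition}

\begin{proof}
The soliton $\sigma_{-a}^*\vp'$ has cone potential $e^{-a}u'$, and it tends to $\vp'$ as $a\to0$. So we may assume that $u'\leq(1-\delta)u$ for some $\delta>0$. By (\ref{growth}), $\vp\geq u'+\vp_*-C$. Consequently, for $0<\ep<1/2$,
\begin{equation}\label{shift}
\Phi_\ep\geq u'+\ep\vp_*-\kappa,\qquad \kappa=C\ep\log(1/\ep).
\end{equation}
Let $F=t\sigma^*_{-\log t}f$. By (\ref{soliton}) and (\ref{ident}),
$$\partial_tF=\Delta_{\omega_t}F\geq0,\qquad |\partial F|^2_{\omega_t}\leq F.$$
Fix $\eta>0$, and let $\Lambda$ be large and $0<\ep'<\ep/2$. On the set $\{F<\Lambda\}\subset\Xr\times[\ep,1]$, consider the function
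$$H=\Phi'_{t-\ep+\ep'}+(\ep-\ep')\vp_*-\Phi_t-t\,g(F),\qquad g(F)=\frac{\eta\Lambda}{\Lambda-F}.$$
On this set $r$ is bounded, because $f\to\infty$ as $r\to\infty$. Also $H\to-\infty$ at the singular set of $X$ and where $F\to\Lambda$. Thus $\{H\geq0\}$ is compact.

At $t=\ep$, the set $\{H\geq0\}$ lies in a compact subset of $\Xr$ which is independent of $\ep'$. There $\Phi_\ep-\ep\vp_*$ is continuous. So (\ref{shift}) and (D) give $H\leq2\kappa$ at $t=\ep$, once $\ep'$ is small.

Suppose that $H$ has a maximum at a time $t>\ep$. At that point $\omega'_{t-\ep+\ep'}\leq\omega_t+t\,dd^cg(F)$. The arithmetic-geometric mean inequality yields
$$g+tg'\partial_tF\leq n\log\Big(1+\frac{tg'\partial_tF+\Lambda g''}{n}\Big)\leq tg'\partial_tF+n\log\Big(1+\frac{2g^3}{n\eta^2\Lambda}\Big).$$
The second inequality uses $g'\partial_tF\geq0$. Since $\log(1+x)\leq3x^{1/3}$, this is impossible when $\eta^2\Lambda>54n^2$.

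Hence $H\leq2\kappa$ everywhere. Set $t=1$, and let successively $\ep'\to0$, $\Lambda\to\infty$, $\eta\to0$ and $\ep\to0$. We obtain $\Phi'_1\leq\Phi_1$.
\end{proof}

\section{Twisted solitons}

From now until the end of Section 6, $u$ is a fixed admissible cone potential.

\begin{lemma}\label{approx}
There are continuous cone potentials $w_j\geq r^2/j$ decreasing to $u$.
\end{lemma}

\begin{proof}
A psh function on a Stein space is a decreasing limit of smooth psh functions \cite[Theorem 5.5]{FN}. Averaging over the compact torus and adding $r^2/j$, we obtain continuous invariant psh functions $v_j\geq r^2/j$ decreasing to $u$. Define
$$\log w_j=\inf_s(\sigma_s^*v_j-s)-1.$$
Then $w_j$ is homogeneous and $w_j\geq r^2/j$. Locally on $Y\setminus\{o\}$, the infimum is attained in a fixed compact interval, so $w_j$ is continuous. It is psh by Kiselman's minimum principle. Exchanging the infima in $s$ and $j$ shows that $w_j$ decreases to $u$.
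\end{proof}

If $u$ is continuous and positive on $Y\setminus\{o\}$, we take $w_j=u$ instead. Let $w$ be any one of the $w_j$. For $N>0$ and $x\geq 0$, set
$$\gamma_N(x)=N\log_+(x/N),\qquad \chi_N(x)=\min(x,N)+\gamma_N(x).$$
The function $\chi_N$ is $C^1$ and concave, with $x\chi_N'(x)=\min(x,N)$. Thus
\begin{equation}\label{key}
\chi_N(w)-\xi\chi_N(w)=\gamma_N(w).
\end{equation}
For $A\leq N$, both $\gamma_N(w)$ and $\chi_N(w)-\chi_A(w)$ are convex nondecreasing functions of $\log w$, so they are psh.

We will solve a regularization of the twisted equation
$$(dd^c\vp)^n=e^{\vp-\xi\vp-\gamma_N(w)}.$$
It agrees with the soliton equation on $\{w<N\}$. In view of (\ref{key}), its solution should be close to $\chi_N(w)$, which equals $w$ on that set.

Choose $M=M(N)>k+N$ so large that $(M-k-N)\ell-\chi_N(w_1)\to\infty$ as $r\to\infty$. For $0<\ep<1$, the function $\max(\gamma_N(w)-M\ell,-1/\ep)$ is continuous and $M\alpha$-psh on $Z$. By Richberg's theorem and averaging, there is a smooth invariant $(M\alpha+\ep\theta)$-psh function $g_\ep$ on $Z$ such that $\gamma=g_\ep+M\ell$ satisfies
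\begin{equation}\label{gamma}
0\leq\gamma-\max\big(\gamma_N(w),\,M\ell-1/\ep\big)\leq\ep.
\end{equation}
Put $\mu_\ep=\prod(|z_i|^2+\ep)^{a_i}dV$. For an invariant $\psi\in C^\infty(Z)$, write
$$\vp=\FS+(M-k)\ell+\psi,\qquad f=\xi\vp,\qquad \omega=\beta+(M-k)\alpha+\ep\theta+dd^c\psi.$$
Then $f$ is smooth on $Z$, and $\omega=dd^c\vp+\ep\theta$ on $X'$. The regularized equation on $Z$ is $\omega^n=e^{\psi-f-g_\ep}\mu_\ep$. On $X'$ it reads
\begin{equation}\label{twisted}
\omega^n=e^{\vp-\FS-f-\gamma+k\ell}\mu_\ep.
\end{equation}

The next lemma contains the cancellation of the Hessian of $f$ mentioned in the introduction.

\begin{lemma}\label{schwarz}
Let $\omega$ be a K\"ahler form on $Z$, and let $S=\tr_\omega\theta$. Suppose that
$$Ric(\omega)-L_\xi\omega\geq-\omega-C_0\theta-dd^cP,$$
where $P$ is smooth, $dd^cP\geq-C_0\theta$ and $|\xi P|\leq C_0$. Then $\Delta_\xi(\log S+P)\geq-C_1(S+1)$, where $C_1$ depends only on $C_0$, $\theta$ and $\xi$.
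\end{lemma}

\begin{proof}
The Chern-Lu inequality is $\Delta\log S\geq S^{-1}\langle Ric(\omega),\theta\rangle_\omega-CS$. We also have
$$\xi S=-\langle L_\xi\omega,\theta\rangle_\omega+\tr_\omega L_\xi\theta.$$
Therefore
$$\Delta_\xi\log S\geq S^{-1}\langle Ric(\omega)-L_\xi\omega,\theta\rangle_\omega-CS-C.$$
For $\eta\geq0$ we have $\langle\eta,\theta\rangle_\omega\leq S\tr_\omega\eta$. Apply this to $\eta=C_0\theta+dd^cP$.
\end{proof}

\begin{lemma}
Equation (\ref{twisted}) has a smooth invariant solution with $\omega>0$ on $Z$.
\end{lemma}

\begin{proof}
Equations of this type were studied by Zhu \cite{Zh}, and ours has the favorable sign. It is the case $t=1$ of
$$(\omega_0+dd^c\psi)^n=e^{\psi-\xi\psi+tF}\omega_0^n,$$
where $\omega_0$ is an invariant K\"ahler form and $F$ is smooth and invariant. At $t=0$, $\psi=0$ is a solution. The linearization $\Delta_\xi-1$ is invertible on invariant functions.

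The maximum principle gives $|\psi|\leq\sup|F|$, and then (\ref{lip}) bounds $\xi\psi$. Lemma \ref{schwarz} applies with $P=0$, and gives $\Delta_\xi(\log S-\Lambda\psi)\geq S-C$ for large $\Lambda$. So $S$ is bounded. Since the volume form is bounded, $\omega$ is uniformly equivalent to $\theta$. Then $\xi\psi$ is bounded in a H\"older norm, and (C) and Schauder theory close the continuity method.
\end{proof}

\section{Partial $C^0$ estimate}

Let $\vp$ be the solution of (\ref{twisted}). The density of the fixed system $\{\Omega_i\}$ with respect to $\vp$ is $\sum|\Omega_i|^2e^{-m\vp}=e^{-m(\vp-\FS)}$. We bound it on both sides, uniformly as the K\"ahler class tends to infinity with $N$.

\begin{proposition}\label{lower}
For every $D\geq1$, there are $A$ and $C$, depending on $D$ and $u$ but not on $w$, $N$ or $\ep$, such that for $N\geq\max(A,D)$,
\begin{equation}\label{low}
\vp-\FS\geq\chi_N(w)-\chi_A(w)+D\ell-C.
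\end{equation}
\end{proposition}

\begin{proof}
Let $\bar\mu=C\prod_{a_i<0}|z_i|^{2a_i}dV$, with $C$ chosen so that $\bar\mu\geq\mu_\ep$ for all $\ep$. Its density lies in $L^{q_0}$ for some $q_0>1$.

We claim that for any given $q$, the function $e^{(k+D)\ell-\gamma_A(u)}$ lies in $L^q(Z)$ when $A$ is large. It is bounded on $\{r\leq1\}$, and $e^{-\gamma_A(u)}\leq(A/u)^A$. On the compact set $K=\{1\leq r^2\leq e\}\subset X'$, all negative powers of $u$ are integrable, by admissibility and Skoda's theorem. Since $\sigma_i^*dV\leq e^{Ci}dV$ for integers $i\geq0$,
$$\int_{\sigma_iK}e^{q(k+D)\ell}u^{-qA}dV\leq Ce^{(C'-qA)i}\int_Ku^{-qA}dV,$$
with $C'$ independent of $A$. Summing over $i$ proves the claim.

Take $q$ large. By H\"older's inequality and (A), there is a bounded function $\rho$ with
$$(\beta+D\alpha+dd^c\rho)^n=c\,e^{(k+D)\ell-\gamma_A(u)}\bar\mu .$$
It is invariant by uniqueness, and it does not depend on $w$, $N$ or $\ep$. Set
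$$v=\chi_N(w)-\chi_A(w),\qquad \underline\vp=\FS+D\ell+\rho+v.$$
Since $v$ is psh and $w\geq u$, we have $(dd^c\underline\vp)^n\geq c\,e^{(k+D)\ell-\gamma_A(w)}\mu_\ep$ on $X'$. The right side has continuous density.

The function $\vp-\underline\vp$ is lower semicontinuous on $X'$. By the choice of $M$, it tends to $+\infty$ with $r$. At a minimum point, (B) and (\ref{lip}) give
$$\omega^n\geq(dd^c\vp)^n\geq c\,e^{(k+D)\ell-\gamma_A(w)}\mu_\ep,\qquad f\geq\xi v-C.$$
Insert these in (\ref{twisted}), and use $\gamma\geq\gamma_N(w)$ and (\ref{key}). At the minimum point we find
$$\vp-\FS\geq\xi v+\gamma_N(w)-\gamma_A(w)+D\ell-C=v+D\ell-C.$$
As $\rho$ is bounded, (\ref{low}) holds everywhere.
\end{proof}

The field $\xi$ extends linearly to $\mathbb C^l$. A \emph{majorant} of $w$ is a smooth positive function $W$ on $\mathbb C^l$ such that $W\geq w$ on $Y$, and $\xi W=W$ outside a compact set. It need not be psh.

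\begin{proposition}\label{upper}
Let $W$ be a majorant of $w$. There are $B$ and $C$, depending only on $W$, such that for $0<\delta\leq1$ and $\ep\leq\ep(N,W,\delta)$,
\begin{equation}\label{up}
\vp-\FS\leq(1+\delta)W-Bb+C.
\end{equation}
\end{proposition}

\begin{proof}
Choose $N'$ such that $\gamma_{N'}(\delta W)-M\ell$ is bounded below. By (\ref{gamma}), for small $\ep$,
\begin{equation}\label{gup}
\gamma\leq\gamma_N(W)+\gamma_{N'}(\delta W)+1.
\end{equation}
Let $h=\chi_N(W)+\chi_{N'}(\delta W)$, so that $h\leq(1+\delta)W$. As $\xi W-W$ is bounded, (\ref{gup}) implies $\xi h+\gamma\leq h+C$.

For $B>0$, the function $\vp-\FS-h+Bb$ attains its maximum at a point $x\in\Xr$. Now $h$ is a concave function of $W$ with slope in $[0,2]$. If we replace this function by its tangent line at $W(x)$, then $x$ remains a maximum point. The derivatives of $W$ grow polynomially, so $dd^cW\leq Ce^{C\ell}\theta$. Hence, at $x$,
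$$\omega\leq C(e^{C\ell}+B)\theta,\qquad f\leq\xi h+C_B.$$
We also have $\mu_\ep\geq ce^{Cb}\theta^n$ and $\ell\leq C(1-b)$. So $\log(\omega^n/\mu_\ep)\leq C_B-C'b$ at $x$, with $C'$ independent of $B$. Take $B=C'$. Then (\ref{twisted}) gives, at $x$,
$$\vp-\FS\leq f+\gamma+\log(\omega^n/\mu_\ep)\leq h-Bb+C,$$
and the proposition follows.
\end{proof}

\begin{proposition}\label{c2}
Let $N$ be large and $\ep\leq\ep(N)$. Then $\vp-\FS$ is bounded on each compact subset of $X'$, and $C^{-1}\theta\leq\omega\leq C\theta$ on each compact subset of $\Xr$. The bounds do not depend on $w$, $N$ or $\ep$.
\end{proposition}

\begin{proof}
We use (\ref{low}) with $D=1$, and (\ref{up}) with $\delta=1$ and a fixed majorant of $w_1$. The function $\vp-\FS$ is $(\beta+\theta)$-psh on $X'$, and $b$ is integrable. The first assertion follows from the sub-mean value inequality.

The second derivative of $s\mapsto\sigma_s^*\vp$ is at least $-C$. Hence
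\begin{equation}\label{fb}
|f|\leq C+\max_\pm(\sigma_{\pm1}^*\vp-\vp)\leq Ce^{-C_2b}.
\end{equation}
The equation gives
$$Ric(\omega)-L_\xi\omega=-\omega+(M\alpha+\ep\theta+dd^cg_\ep)+\beta-k\alpha-\ep L_\xi\theta+Ric(\mu_\ep).$$
The term in parentheses is nonnegative, and no other term after $-\omega$ involves $N$ or $w$. The functions $\log(|z_i|^2+\ep)$ are $C\theta$-psh and have bounded derivative along $\xi$, uniformly in $\ep$. So Lemma \ref{schwarz} applies, with uniform constants, to
$$P=\sum_{a_i>0}a_i\log(|z_i|^2+\ep).$$
This treatment of the singular density follows \cite{Pa,BBEGZ}, and the barrier below is that of Tsuji \cite{Ts}.

Let $U=\vp-\vp_*$. By (\ref{low}), $U\geq-b-C$. Also $\Delta_\xi U\leq-S+f+C$. Fix $\Lambda\geq\max(C_1+1,C_2)$. The function $H=\log S+P-\Lambda U$ attains its maximum in $\Xr$, and
$$\Delta_\xi H\geq S-C(1+|f|).$$
At the maximum, (\ref{fb}) gives $S\leq Ce^{-C_2b}$, and hence $H\leq C$. Thus $S\leq Ce^{\Lambda U-P}$ everywhere. This bounds $\omega$ from below on compact subsets of $\Xr$. On such sets $\omega^n$ is bounded above, by (\ref{twisted}), (\ref{fb}) and $\gamma\geq0$. So $\omega$ is bounded above as well.
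\end{proof}

\section{Limiting expanding solitons}

By Proposition \ref{c2}, the solutions are precompact in $C^{1,a}_{loc}(\Xr)$ for every $a<1$. For $w=w_j$, let $\ep\to0$ and then $N\to\infty$, along subsequences. By (\ref{mu}) and (\ref{gamma}), the limit $\vp_j$ solves
$$(dd^c\vp_j)^n=e^{\vp_j-\xi\vp_j}$$
on $\Xr$ in the sense of Bedford-Taylor. Its Laplacian is locally bounded, and the right side is positive and H\"older continuous. By (C) and Schauder theory, $\vp_j$ is smooth on $\Xr$. It extends to a locally bounded psh weight on the normal variety $X$.

The weight $\vp_j$ inherits the bounds of Proposition \ref{c2}. For every $D\geq1$ and every majorant $W$ of $w_j$, it also satisfies
\begin{equation}\label{two}
w_j-\chi_{A_D}(w_j)+D\ell-C_D\ \leq\ \vp_j-\FS\ \leq\ W-B_Wb+C_W,
\end{equation}
with constants independent of $j$.

Majorants are obtained as follows. Let $\hat w$ be smooth and positive on $\mathbb C^l\setminus\{0\}$, with $\xi\hat w=\hat w$ and $\hat w>w_j$ on $Y\setminus\{o\}$. A regularized maximum of $\hat w$ and $1$ is then a majorant, with $W\leq\hat w+C$. By upper semicontinuity, any cone potential is the infimum of the functions $\hat w$ of this kind which exceed it.

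\begin{lemma}\label{asym}
As $s\to\infty$, $e^{-s}(\sigma_s^*\vp_j-\FS)\to w_j$ locally uniformly on $X$. In particular, $\vp_j-\FS=w_j+o(r^2)$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Pull (\ref{two}) back by $\sigma_s$. On compact subsets of $X'$ we get, for $s\geq 0$,
$$w_j-C(1+s)e^{-s}\leq e^{-s}(\sigma_s^*\vp_j-\FS)\leq\hat w+e^{-s}(C+Cs-Bb).$$
Since $\hat w$ is arbitrary, there is convergence in $L^1_{loc}(X')$. The lower bound is already uniform. As $w_j$ is continuous, (D) gives the uniform upper bound.
\end{proof}

\begin{lemma}\label{grad}
The function $f_j=\xi\vp_j$ satisfies $\xi f_j\leq f_j$ on $\Xr$.
\end{lemma}

\begin{proof}
We drop the index $j$. Each $\sigma_s^*\vp$ solves the same equation as $\vp$, so
$$\Delta(\sigma_s^*\vp-\vp)\geq\log\frac{\sigma_s^*\omega^n}{\omega^n}=(\sigma_s^*\vp-\vp)-\xi(\sigma_s^*\vp-\vp).$$
For $0<h<1$, it follows that
$$V=\frac{1+h}2\,\sigma^*_{-\log(1+h)}\vp+\frac{1-h}2\,\sigma^*_{-\log(1-h)}\vp-\vp$$
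satisfies $\Delta_\xi V\geq V$. The coefficients are chosen so that the terms in $w$ cancel, and Lemma \ref{asym} gives $V=o(r^2)$. By convexity, $f$ is locally bounded on $X$ and
$$f\geq\vp-\sigma_{-1}^*\vp=(1-e^{-1})w+o(r^2).$$
So for $\delta>0$, the function $V-\delta f$ is locally bounded and tends to $-\infty$ as $r\to\infty$.

Suppose that $V-\delta f$ is positive somewhere. Let $U=\vp-\vp_*+C$, with $C$ chosen so that $U\geq0$. Then $U\to\infty$ at the singular set, and $\Delta_\xi U\leq f+C$. For all small $\eta>0$, the function $V-\delta f-\eta U$ has a maximum of size at least some fixed $c>0$. It is attained in $\Xr$, within a fixed bounded set. At that point, using $\Delta_\xi f=f$,
$$0\geq V-\delta f-\eta(f+C)\geq c-C'\eta,$$
which is false for small $\eta$.

Thus $V\leq\delta f$ for all $\delta>0$, and so $V\leq0$. Finally, $V=\frac{h^2}2(\xi f-f)+o(h^2)$ as $h\to0$.
\end{proof}

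\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{limit} and Proposition \ref{adm}, the map $\vp\mapsto u$ is well defined and has admissible values. Proposition \ref{comparison} gives (2) and injectivity.

Given an admissible $u$, consider the weights $\vp_j$ constructed above. Their local bounds are uniform in $j$. So a subsequence converges in $C^{1,a}_{loc}(\Xr)$ to an invariant, locally bounded psh weight $\vp$. As before, $\vp$ is smooth on $\Xr$ and solves $\omega^n=e^{\vp-f}$. Lemma \ref{grad} says that $\sigma_s^*f_j\leq e^sf_j$ for $s\geq0$. This passes to the limit, so $|\partial f|^2=\xi f\leq f$.

If $\hat w>u$ on $Y\setminus\{o\}$, then $\hat w>w_j$ there for large $j$, by compactness of $\{r=1\}\subset Y$. So (\ref{two}) gives
\begin{equation}\label{final}
u-\chi_{A_D}(u)+D\ell-C_D\leq\vp-\FS\leq\hat w-Bb+C
\end{equation}
for every $D\geq 1$ and every such $\hat w$. Pulling back by $\sigma_s$ shows that the limit (\ref{cone}) equals $u$ at every point of $\Xr$.

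It remains to check that $f\to\infty$. Let $x=\sigma_sx'\in\Xr$, with $r(x')=1$ and $s>0$. By convexity and (\ref{final}),
$$sf(x)\geq(\sigma_s^*\vp-\vp)(x')\geq D\ell(x)-Cs-C_D\geq(cD-C)s-C'_D,$$
where $c,C>0$ do not depend on $D$. Since $D$ is arbitrary, $f\to\infty$ as $r\to\infty$. Hence $\vp\in\cE$, which proves (1).

In the situation of (3) we took $w_j=u$, so (3) is Lemma \ref{asym}.
\end{proof}

\section{Flows through the cone}

\begin{proof}[Proof of Theorem \ref{flip}]
Since $X^-$ is a resolution of $Y$, the variety $X^+$ is the canonical modification of $Y$, and it satisfies (\ref{setup}). By Theorem \ref{main}, it suffices to construct $u$ and to show that $u\geq cr^2$. Time-zero limits of shrinking solitons are studied in \cite{LZ}; we give a direct proof of what we need.

Write $\omega=\omega^-$ and $Ric(\omega)+dd^cf=\omega$, with $L_\xi\omega=dd^cf$. The volume form $e^{-\phi}=e^{-f}\omega^n$ defines a weight $\phi$ on $-K_{X^-}$ with $dd^c\phi=\omega$. Normalize $f$ by $f=\xi\phi$. Then
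$$(\Delta-\xi)f=-f,\qquad R=n+f-|\partial f|^2.$$
On a complete shrinking soliton, $R\geq0$ \cite{PRS} and $f\to+\infty$ at infinity \cite{CZ}. So $0\leq\xi f\leq f+n$, and $e^{-s}\sigma_s^*(f+n)$ decreases in $s$. As in Lemma \ref{limit}, its limit agrees almost everywhere with a cone potential $u$, and $e^{-s}(\sigma_s^*\phi-\phi)\to u$ in $L^1_{loc}$. This gives the convergence of currents. The bound $u\leq Cr^2$ follows from homogeneity.

The function $\log r^2$ is psh, and $\xi\log r^2=1$. On $\{f>0\}$ we therefore have, in the sense of distributions,
$$(\Delta-\xi)(\log r^2-\log f)\geq-1+1+f^{-2}|\partial f|^2\geq0.$$
The compact set $\{f\leq1\}$ is nonempty, since $f=-\Delta f\leq0$ at a minimum. Choose $c_0>\max_{\{f\leq1\}}\log r^2$. Let $v=(\log r^2-\log f-c_0)_+$ on $\{f\geq1\}$, and extend it by zero. Then $v$ is a continuous nonnegative subsolution of $\Delta-\xi$ on $X^-$.

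On $K=\{1\leq r^2\leq e\}$ we have $\sigma_s^*\phi-\phi\geq s-C$ for $s\geq0$, because $f\geq 1$ for large $r$. Thus $\int_{\sigma_sK}e^{-\phi}\leq Ce^{-s}$, and so $v\in L^2(e^{-\phi})$. The operator $\Delta-\xi$ is symmetric for the measure $e^{-\phi}$. As in Yau's Liouville theorem \cite{Y}, for compactly supported cut-off functions $\zeta$,
$$\int\zeta^2|\partial v|^2e^{-\phi}\leq4\int v^2|\partial\zeta|^2e^{-\phi}.$$
By completeness, $v$ is constant, and hence zero. Therefore $r^2\leq C(f+n+1)$ on $X^-$. Pulling back by $\sigma_s$, multiplying by $e^{-s}$ and letting $s\to\infty$, we get $r^2\leq Cu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tangent}]
Fix $a>0$. Let $\Phi^\pm_t$ be the flows (\ref{Phi}) of the solitons $\sigma_{\pm a}^*\vp$. By Theorem \ref{main}(3), $\Phi_t^\pm-t\FS\to e^{\pm a}u$ locally uniformly as $t\to0$. Choose $r_1<r_0$ such that $e^{-a/2}u\leq v\leq e^{a/2}u$ on $\{r\leq r_1\}$. Then choose $t_1>0$ such that on $\{r=r_1\}$,
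$$\Phi^-_t-t\FS\leq\Psi_{t'}-t'\FS\leq\Phi_t^+-t\FS\qquad\text{for all }t,t'\leq2t_1.$$

For $0<\ep<t_1$, consider $H=\Phi^-_t+\ep\vp_*-\Psi_{t+\ep}$ on $(\Xr\cap\{r\leq r_1\})\times(0,t_1]$. It tends to $-\infty$ at the singular set. It has no maximum with $r<r_1$ and $t>0$, since at such a point $dd^c\Phi_t^-<dd^c\Psi_{t+\ep}$, which forces $\partial_tH<0$. On $\{r=r_1\}$, and in the limit $t\to0$, it is bounded above by a constant which tends to zero with $\ep$. Hence $\Phi_t^-\leq\Psi_t$. The same argument applied to $\Psi_t+\ep\vp_*-\Phi^+_{t+\ep}$ gives $\Psi_t\leq\Phi_t^+$.

By (\ref{Phi}), this says that for $t\leq t_1$,
$$\sigma_{-a}^*\vp\ \leq\ t^{-1}\sigma_{\log t}^*\Psi_t-n\log t+n\ \leq\ \sigma_a^*\vp\qquad\text{on }\Xr\cap\{r^2\leq r_1^2/t\}.$$
Since $f$ is locally bounded on $X$, we have $\sigma_{\pm a}^*\vp\to\vp$ locally uniformly as $a\to0$.
\end{proof}

\end{document}
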